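\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\usepackage[unicode]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sloc}{\mathrm{sloc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

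\begin{document}

\title[Spectral multipliers on general two-step groups]{Spectral multipliers on general two-step stratified Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be any sub-Laplacian on a two-step stratified Lie group of topological dimension $d$ and homogeneous dimension $Q$, and let $D=\max\{d,Q-4\}$. We prove a Mikhlin--H\"ormander theorem under the condition $s>D/2$, and an $L^p$-spectral multiplier theorem under the condition $s>D(1/p-1/2)$ for $1<p\le 6/5$. The sharp Euclidean conditions therefore suffice whenever the second layer has dimension $d_2\le4$, and in particular whenever $d\le 8$. Both dimensions are optimal. The Euclidean conditions also suffice if all nonzero skew-symmetric forms of the group have rank at least $d_2-1$. The proof uses no regularity of the eigenvalues or spectral projections of these forms.
\end{abstract}

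\maketitle

\section{Introduction}

\subsection{Spectral multipliers}
Fix a nonzero $\eta\in C_c^\infty(0,\infty)$, and for a bounded Borel function $F:\R\to\C$ put
\[
\|F\|_{L^2_{s,\sloc}}=\sup_{t>0}\|F(t\,\cdot\,)\eta\|_{L^2_s(\R)}.
\]
Let $\Delta$ be the Laplacian on $\R^d$. If this norm is finite for some $s>d/2$, then $F(-\Delta)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$ \cite{Hoe60}. For a single exponent $1<p\le 2(d+1)/(d+3)$, the condition $s>d(1/p-1/2)$ is enough \cite{Fe73,Ch85,Se86}. Results of the second kind are called \emph{$p$-specific}. They do not follow from the first kind by interpolation, and they contain sharp bounds for Bochner--Riesz means.

\subsection{Sub-Laplacians}
For a sub-Laplacian on a stratified group of homogeneous dimension $Q$, the condition $s>Q/2$ is sufficient by Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe90}. M\"uller and Stein \cite{MueSt94} and Hebisch \cite{He93} discovered that on Heisenberg (type) groups one may replace $Q$ by the smaller topological dimension $d$. Martini, M\"uller and Nicolussi Golo \cite{MaMueNi23} showed that an $L^p$-estimate always requires $s\ge d\,|1/p-1/2|$. It is a central problem to decide on which groups these Euclidean conditions are sufficient.

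Among two-step groups, $s>d/2$ is known to suffice on M\'etivier groups \cite{Ma12} and for suitable sub-Laplacians on groups of Heisenberg--Reiter type \cite{Ma15}. Martini and M\"uller \cite{MaMue14} proved it whenever $d\le7$ or the second layer has dimension at most two. For an arbitrary two-step group they showed that the threshold is strictly less than $Q/2$ \cite{MaMue16}. See \cite{HaYa26} for a recent account and a result in step three.

\subsection{M\'etivier groups versus general two-step groups}
Let $G$ be a two-step stratified Lie group with Lie algebra $\g=\g_1\oplus\g_2$, where $\g_2=[\g_1,\g_1]\ne\{0\}$ is central. We write
\[
d_1=\dim\g_1,\quad d_2=\dim\g_2,\quad d=d_1+d_2,\quad Q=d_1+2d_2.
\]
Let $L=-(X_1^2+\dots+X_{d_1}^2)$ be the sub-Laplacian associated with a basis of $\g_1$, which we declare to be orthonormal. For $\mu\in\g_2^*$, define the form $\omega_\mu$ and the skew-symmetric matrix $J_\mu$ by
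\[
\omega_\mu(x,x')=\mu([x,x'])=\langle J_\mu x,x'\rangle,\quad x,x'\in\g_1.
\]
The linear map $\mu\mapsto J_\mu$ is injective. M\'etivier groups are those for which $J_\mu$ is invertible whenever $\mu\neq0$.

Niedorf proved sharp $p$-specific estimates on M\'etivier groups with $d_2\ge2$ \cite{NiM} and asked whether they hold beyond this class. In \cite{NiD} he treated certain degenerate groups, for which $J_\mu$ has constant rank at least $d_2-1$, splits into fixed blocks with a single nonzero singular value each, and satisfies a further condition on its kernel. The Heisenberg groups were treated by M\"uller, Niedorf, Seeger and Stovall \cite{MNSS26}.

There are two obstacles in the general case. The rank of $J_\mu$ may jump. Moreover, the known weighted estimates on the second layer require derivatives of the eigenvalues and spectral projections of $J_\mu$, which are singular where eigenvalues meet.

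\subsection{Statement of the main results}
Our first result has no hypothesis on the group or the sub-Laplacian.

\begin{theorem}\label{thm:main}
Let $L$ be a sub-Laplacian on a two-step stratified Lie group $G$. Put
\[
D=\max\{d,Q-4\}\quad\text{and}\quad p_*=6/5.
\]
Then the following statements hold.
\begin{enumerate}
\item If $s>D/2$, then $F(L)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p<\infty$, with norms at most a constant times $\|F\|_{L^2_{s,\sloc}}$.
\item If $1<p\le p_*$ and $s>D(1/p-1/2)$, then
\[
\|F(L)\|_{p\to p}\le C_{p,s}\|F\|_{L^2_{s,\sloc}}.
\]
\item If $1\le p\le p_*$ and $\delta>D(1/p-1/2)-1/2$, then the Bochner--Riesz means $(1-tL)_+^\delta$, $t>0$, are uniformly bounded on $L^p(G)$.
\end{enumerate}
In particular, these statements hold with $D=d$ if $d_2\le4$, and hence if $d\le8$.
\end{theorem}

For the last assertion, note that $d_2\le\binom{d_1}{2}$, so $d_2\ge5$ forces $d\ge9$. When $D=d$, the conditions in (1) and (2) are sharp up to the endpoint by \cite{MaMueNi23}.

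We deduce Theorem~\ref{thm:main} from a finer result. Write $|A|$ for the Hilbert--Schmidt norm of a matrix, and give $\g_2^*$ the norm $|\mu|=|J_\mu|$. Let
\[
M_\mu=I+J_\mu,\qquad \cC_\mu=\{\nu\in\g_2^*:|J_\nu M_\mu^{-1}|\le1\},
\]
and define
\begin{equation}\label{eq:beta}
\cV(t)=\int_{t\le|\mu|\le2t}\frac{d\mu}{|\cC_\mu|\det M_\mu},\qquad
\beta=\limsup_{t\to\infty}\frac{\log\cV(t)}{\log t}.
\end{equation}
Roughly speaking, $\cV(t)$ is the sum of the volumes of the essentially different ellipsoids $\{x:|x|^2+|J_\mu x|^2\le1\}$ with $|\mu|\sim t$. The number $\beta$ depends on $\g$ but not on $L$. Let $\beta_+=\max\{\beta,0\}$.

\begin{theorem}\label{thm:beta}
For every sub-Laplacian on a two-step stratified Lie group, the statements \textup{(1)--(3)} of Theorem~\ref{thm:main} hold with $D=d+\beta_+$ and with $p_*$ given by
\[
\frac1{p_*}-\frac12=\frac1{q_*},\qquad q_*=\max\big\{3,\min\{d_1+1,-2\beta\}\big\}.
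\]
\end{theorem}

\begin{corollary}\label{cor:rank}
If $\rho:=\min_{\mu\ne0}\rank J_\mu\ge d_2-1$, then \textup{(1)--(3)} hold with $D=d$ and
\[
q_*\ge\max\big\{3,\min\{d_1+1,2(\rho-d_2+1)\}\big\}.
\]
They also hold with $D=d$ and $p_*=6/5$ for every sub-Laplacian on a direct product of such groups.
\end{corollary}

Thus, of the hypotheses in \cite{NiD}, only the lower bound on the rank is needed. On M\'etivier groups $\beta=-d_1$, so that $p_*=2(d_1+1)/(d_1+3)$. This range contains those of \cite{NiM} and \cite{MNSS26}.

Finally, none of the numbers $4$ and $8$ in Theorem~\ref{thm:main} can be increased.

\begin{theorem}\label{thm:example}
There is a sub-Laplacian on a two-step group with $(d_1,d_2)=(4,5)$ for which statement \textup{(1)} holds for $s>5$ and fails for $s<5$. Here $d=9$ and $Q-4=10$.
\end{theorem}

We do not claim that the range of $p$ is optimal, and we do not determine the threshold in general when $\beta>0$. It can be smaller than $(d+\beta)/2$, see Remark~\ref{rem:constant}.

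\subsection{Structure of the paper}
Section~\ref{sec:sketch} outlines the argument, and Section~\ref{sec:spectral} sets up the decompositions. Section~\ref{sec:reduction} reduces the theorems to a dyadic estimate. Section~\ref{sec:numerology} contains the algebraic input. The two analytic ingredients are proved in Sections~\ref{sec:plancherel} and~\ref{sec:restriction} and combined in Section~\ref{sec:proof}. Theorem~\ref{thm:example} is proved in Section~\ref{sec:example}.

\subsection{Notation}
We use exponential coordinates, in which
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']).
\]
The Carnot--Carath\'eodory distance from $g\in G$ to the identity is $|g|$. The operator norm of a matrix is $\|A\|$, and the singular values of $J_\mu$ are $\sigma_1(\mu)\le\dots\le\sigma_{d_1}(\mu)$. For $1\le p<2$ we always put $1/q=1/p-1/2$. We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $G$, $L$, the exponents, $\eps$ and the cutoff $\psi$ below.

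\section{Sketch of the proof}\label{sec:sketch}

It suffices to treat multipliers that live at energy $L\sim1$ and whose Fourier transforms are supported in $[-R,R]$. These are superpositions of Schr\"odinger waves at times $|t|\le R$. Their kernels should be concentrated near geodesics of length $O(R)$. We describe the geometry after dilating this length to one.

\subsection{The boxes}
A geodesic with vertical momentum $\mu$ has horizontal velocity $e^{tJ_\mu}\xi$, so its first-layer component stays in the ellipsoid $\{|M_\mu x|\lesssim1\}$. Its second-layer component in a direction $\nu$ is the area integral $\frac12\int\langle J_\nu x,\dot x\rangle\,dt$. An integration by parts shows that this is bounded if $J_\nu=A_1M_\mu+M_\mu^\intercal A_2$ with bounded matrices $A_1,A_2$. Such $\nu$ form an ellipsoid $\cB_\mu$. The geodesic therefore stays in the product of $\{|M_\mu x|\lesssim1\}$ with a multiple of the polar of $\cB_\mu$.

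This box is essentially constant while $\mu$ ranges over a cell $\mu_j+\frac12\cC_{\mu_j}$. Since the twisted Laplacians are quadratic operators, the classical computation applies to them exactly, and no spectral projection has to be differentiated.

\subsection{The spectral multiplier estimates}
We decompose $\g_2^*$ into these cells. For $p=1$, the Cauchy--Schwarz inequality bounds the contribution of the $j$-th cell by about
\[
R^{d/2}\big(|\cC_{\mu_j}|/|\cB_{\mu_j}|\big)^{1/2}(\det M_{\mu_j})^{-1/2}.
\]
The key point is that $\sum_j|\cC_{\mu_j}|/|\cB_{\mu_j}|$ is at most a power of $\log R$ on \emph{every} two-step group. This follows from B\'ezout's theorem. The sum $\sum_j(\det M_{\mu_j})^{-1}$ is what $\beta$ measures.

For $p>1$ we use Fefferman's argument \cite{Fe73}, which applies because each box is an approximate subgroup. The necessary restriction type estimate loses a factor if $J_\mu$ is far from singular, but in that case the box is small enough to compensate.

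Dyadic localization in $|\mu|$ and weights on the second layer come from \cite{Ma15,MaMue14}. Their combination with restriction type estimates is due to Niedorf \cite{NiM,NiD}, who uses a decomposition into caps in \cite{NiD}. Our cells are an anisotropic version of these caps.

\section{Spectral decompositions}\label{sec:spectral}

\subsection{Twisted Laplacians}
Let $f^\mu(x)=\int f(x,u)e^{-i\mu(u)}\,du$, and define $a(\bU)$ by $(a(\bU)f)^\mu=a(\mu)f^\mu$. Then $(F(L)f)^\mu=F(L_\mu)f^\mu$, where
\[
L_\mu=P_1^2+\dots+P_{d_1}^2,\qquad P=-i\nabla_x+\tfrac12J_\mu x.
\]
If $F$ is a Schwartz function, then $F(L)f=f*\cK_F$ with $\cK_F\in\mathcal S(G)$ \cite{Hu84}. If $F$ is supported in a fixed compact subset of $(0,\infty)$, then by \cite{Ch91,MaMe90}
\begin{equation}\label{eq:CMM}
\int_G|\cK_F(g)|(1+|g|)^a\,dg\lesssim\|F\|_{L^2_s}\quad\text{for } a\ge0,\ s>Q/2+a.
\end{equation}

Given $\mu$, split $x=x_0+x_1+\dots+x_n$ orthogonally. Here $x_0$ lies in $\ker J_\mu$, which has dimension $n_0$, and $x_j$ lies in an invariant plane on which $J_\mu^2=-b_j^2<0$. The spectrum of $L_\mu$ is contained in $[\sum_jb_j,\infty)$. For $\re z>0$, the kernel $h_z$ of $e^{-zL}$ is given by Mehler's formula
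\begin{gather}
h_z^\mu(x)=(4\pi z)^{-n_0/2}e^{-|x_0|^2/(4z)}\prod_{j=1}^nh_z(b_j,x_j),\label{eq:mehler}\\
h_z(b,y)=\frac{b\,e^{-\frac b4\coth(zb)|y|^2}}{4\pi\sinh(zb)}
=\frac b{2\pi}\sum_{k=0}^\infty e^{-z(2k+1)b}\,\ell_k(\tfrac12b|y|^2).\label{eq:laguerre}
\end{gather}
Here $\ell_k(s)=L_k(s)e^{-s/2}$ are the Laguerre functions, which satisfy $|\ell_k|\le1$ on $[0,\infty)$. The series is the spectral expansion in one plane. See \cite{Th93,MaMue14} for these facts.

\begin{lemma}\label{lem:laguerre}
For $s\ge0$ we have $\ell_k(s)=\int_\R e^{is\xi}f_k(\xi)\,d\xi$, where $\|f_k\|_1\lesssim\log(k+2)$.
\end{lemma}

\begin{proof}
The Laplace transform of $L_k$ is $(z-1)^kz^{-k-1}$. Hence the Fourier transform of $\ell_k(|\cdot|)$ is $2\re\big[(i\xi-\frac12)^k(i\xi+\frac12)^{-k-1}\big]$. This is $O((1+|\xi|)^{-1})$ for all $\xi$, and $O((k+1)\xi^{-2})$ for $|\xi|\ge k+1$.
\end{proof}

Since $L_\mu$ is the Weyl quantization of a real quadratic form, $e^{-itL_\mu}$ is a metaplectic operator. It preserves $\mathcal S(\g_1)$ and acts on it smoothly in $(t,\mu)$ \cite[Chapter~4]{Fo89}. From $i[L_\mu,x]=2P$ and $i[L_\mu,P]=2J_\mu P$ we get, with $A(t)=e^{itL_\mu}Ae^{-itL_\mu}$,
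\begin{equation}\label{eq:egorov}
P(t)=e^{2tJ_\mu}P,\qquad x(t)=x+2\Gamma(t)P,\qquad \Gamma(t)=\int_0^te^{2sJ_\mu}\,ds.
\end{equation}

\subsection{Boxes and cells}
For a matrix $M$ with $|Mx|\ge|x|$ for all $x\in\g_1$, let
\[
\cB(M)=\{\nu\in\g_2^*:J_\nu=A_1M+M^\intercal A_2\text{ for some }A_1,A_2\text{ with }|A_1|^2+|A_2|^2\le1\}.
\]
This is an ellipsoid containing the unit ball, and $\cB(SM)\subseteq\|S\|\cB(M)$. We put
\[
N_M(x,u)=|Mx|+\sup_{\nu\in\cB(M)}|\nu(u)|^{1/2}.
\]
For $\nu\in\cB(M)$ we have $|\langle J_\nu x,x'\rangle|\le2|Mx||Mx'|$. Therefore, uniformly in $M$,
\begin{equation}\label{eq:gauge}
N_M(gg')\le\tfrac32\big(N_M(g)+N_M(g')\big),\qquad
|\{N_M\le\lambda\}|=\frac{c\,\lambda^Q}{|\det M|\,|\cB(M)|},
\end{equation}
and $N_M(g^{-1})=N_M(g)$. Since $|M_\mu x|^2=|x|^2+|J_\mu x|^2$, we may define $\cB_\mu=\cB(M_\mu)$.

The ellipsoid $\cC_\mu$ is the unit ball of the norm $|\nu|_\mu=|J_\nu M_\mu^{-1}|$, and
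\begin{equation}\label{eq:cell}
|\nu|_\mu\le|\nu|,\qquad|\mu|_\mu\le\sqrt{d_1}.
\end{equation}
If $|\mu'-\mu|_\mu\le1/2$, then $M_{\mu'}=SM_\mu$ with $S=I+J_{\mu'-\mu}M_\mu^{-1}$, and $\|S\|,\|S^{-1}\|\le2$. Consequently $\cC_\mu$, $\cB_\mu$, $\det M_\mu$ and $1+\sigma_m(\mu)$ change only by bounded factors on $\mu+\frac12\cC_\mu$.

In particular, the norms $|\cdot|_\mu$ form a slowly varying metric. By \cite[Lemma~18.4.4]{Hoe85} there are points $\mu_j$ and smooth functions $\chi_j\ge0$ with $\sum_j\chi_j=1$ such that the sets $\mu_j+\frac12\cC_{\mu_j}$ have bounded overlap, and
\begin{equation}\label{eq:partition}
\supp\chi_j\subseteq\mu_j+\tfrac14\cC_{\mu_j},\qquad|\partial_\nu^k\chi_j|\le C_k|\nu|_{\mu_j}^k.
\end{equation}

We also need the following standard form of almost orthogonality. It is obtained by interpolating between $p=1$ and $p=2$.

\begin{lemma}\label{lem:orth}
Let $S_j=m_j(L)$, or $S_j=m_j(\bU)$, be uniformly bounded on $L^1$ and on $L^2$. Suppose that the supports of the $m_j$ have bounded overlap. Then, for $1\le p\le2$,
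\[
\Big\|\sum_jS_jf_j\Big\|_p\lesssim\big\|(\|f_j\|_p)_j\big\|_{\ell^p},\qquad
\big\|(\|S_jf\|_p)_j\big\|_{\ell^{p'}}\lesssim\|f\|_p.
\]
\end{lemma}

\section{Reduction to dyadic spectral multipliers}\label{sec:reduction}

From now on, $\psi\in C_c^\infty(0,\infty)$, $R\ge2$, and $H\in L^2(\R)$ is a function with $\supp\hat H\subseteq[-R,R]$. The next result is of a type due to Carbery \cite{Ca86} and Seeger \cite{Se88}; compare \cite[Section~4]{NiM}. We include the proof in order to cover $p=1$.

\begin{proposition}\label{prop:reduction}
Let $1<p_*<2$ and $D(1/p_*-1/2)\ge1/2$. Suppose that
\begin{equation}\label{eq:dyadic}
\|(H\psi)(L)\|_{p\to p}\le C_{p,\psi,\eps}R^{D/q+\eps}\|H\|_2
\end{equation}
for $1\le p\le p_*$ and all $\eps>0$, $\psi$, $R$ and $H$. Then \textup{(1)--(3)} of Theorem~\ref{thm:main} hold. For \textup{(1)}, only the case $p=1$ is needed.
\end{proposition}

\begin{proof}
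Fix $p$ and $s>D/q$, and let $\|F\|_{L^2_{s,\sloc}}=1$. We may assume $\sum_j\eta(4^j\lambda)=1$ for $\lambda>0$. Choose $\psi=1$ on $\supp\eta$, and $\tilde\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\psi$. Write
\[
F(4^{-j}\cdot)\eta=\sum_{n\ge1}H_{j,n},\qquad\supp\hat H_{j,n}\subseteq[-2^n,2^n],\qquad\|H_{j,n}\|_2\lesssim2^{-ns}.
\]
Then $F(L)=\sum_{j,n}T_{j,n}$ with $T_{j,n}=(H_{j,n}\psi)(4^jL)$. As $s>1/2$, the partial sums are uniformly bounded on $L^2$, and it suffices to estimate them uniformly. By \eqref{eq:dyadic}, \eqref{eq:CMM} and homogeneity, there are $\delta_0,A>0$ such that $T_{j,n}$ and its kernel $\cK_{j,n}$ satisfy
\begin{equation}\label{eq:Tjn}
\|T_{j,n}\|_{p\to p}\lesssim2^{-\delta_0n},\qquad\int|\cK_{j,n}(g)|(1+2^{-j}|g|)\,dg\lesssim2^{An}.
\end{equation}
In particular, $F(L)$ is bounded on $L^p$ if $F\in L^2_s$ has compact support in $(0,\infty)$. Statement (3) follows by homogeneity, since $(1-\lambda)^\delta_+$ is, on $[0,\infty)$, the sum of a function in $C_c^\infty(\R)$ and such an $F$ if $s<\delta+1/2$.

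We show that $F(L)$ is of weak type $(p,p)$. Then (1) and (2) follow from Marcinkiewicz interpolation and duality, because the condition on $s$ is open in $p$. Let $f\in L^p\cap L^2$, $\|f\|_p=1$ and $\alpha>0$. Take a Calder\'on--Zygmund decomposition $f=f_0+\sum_ib_i$ with $\|f_0\|_2^2\lesssim\alpha^{2-p}$. The $b_i$ have mean zero and disjoint supports contained in balls $B_i$ of radius $2^{l_i}$, and
\[
\sum_i|B_i|\lesssim\alpha^{-p},\qquad\sum_i\|b_i\|_1\lesssim\alpha^{1-p},\qquad\sum_i\|b_i\|_p^p\lesssim1.
\]
The $L^2$-bound takes care of $f_0$. Put $k=l_i-j$. Then
\[
\|T_{j,n}b_i\|_{L^1(G\setminus2B_i)}\lesssim2^{An-|k|}\|b_i\|_1.
\]
For $k\ge0$ this is immediate from \eqref{eq:Tjn}. For $k<0$, use $T_{j,n}=T_{j,n}\tilde\psi(4^jL)$ and $\|\tilde\psi(4^jL)b_i\|_1\lesssim2^k\|b_i\|_1$. Hence all terms with $|k|>(A+1)n$ together have $L^1$-norm $O(\alpha^{1-p})$ outside $\bigcup_i2B_i$.

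Now let $b^{(l)}=\sum_{l_i=l}b_i$. Lemma~\ref{lem:orth} with $S_j=\tilde\psi(4^jL)$ gives
\[
\Big\|\sum_jT_{j,n}b^{(j+k)}\Big\|_p\lesssim2^{-\delta_0n}\Big(\sum_j\|b^{(j+k)}\|_p^p\Big)^{1/p}\lesssim2^{-\delta_0n}.
\]
This is summable over $|k|\le(A+1)n$ and $n\ge1$. Chebyshev's inequality finishes the proof.
\end{proof}

\section{On the numerology of two-step groups}\label{sec:numerology}

We begin with the volume estimate that holds on every two-step group.

\begin{proposition}\label{prop:volume}
For $R\ge2$ we have $\displaystyle\int_{|\mu|\le R}\frac{d\mu}{|\cB_\mu|}\lesssim(\log R)^{d_1}$.
\end{proposition}

\begin{proof}
For $1\le k\le d_1$, let $\Phi_k(\mu)$ be the vector of all $k\times k$ minors of $M_\mu$. It is a polynomial in $\mu$ of degree at most $k$. We claim that there is $c>0$ such that
\begin{equation}\label{eq:minors}
|\partial_\nu\Phi_k(\mu)|\le|\Phi_k(\mu)|\ \text{ for all }k\quad\Longrightarrow\quad c\nu\in\cB_\mu.
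\end{equation}
Choose orthonormal bases of the domain and of the target in which $M_\mu$ is diagonal, with entries $m_1\ge\dots\ge m_{d_1}\ge1$. This does not change the norms in \eqref{eq:minors}, and $|\Phi_k(\mu)|\sim m_1\cdots m_k$. Let $(a_{ij})$ be the matrix of $J_\nu=\partial_\nu M_\mu$ in these bases.

Given $i,j$, let $k=\min\{i,j\}$, and consider the minor with rows $1,\dots,k-1,i$ and columns $1,\dots,k-1,j$. Its derivative at $\mu$ in the direction $\nu$ is
\[
m_1\cdots m_{k-1}\Big(a_{ij}+\delta_{ij}m_k\sum_{l<k}\frac{a_{ll}}{m_l}\Big).
\]
By induction on $k$, the hypothesis of \eqref{eq:minors} gives $|a_{ij}|\lesssim m_{\min\{i,j\}}$. Splitting $(a_{ij})$ into its lower and upper triangular parts, we obtain $J_\nu=A_1M_\mu+M_\mu A_2$ with bounded $A_1,A_2$. Moreover $M_\mu=M_\mu^\intercal O$, where $O=(I-J_\mu)^{-1}(I+J_\mu)$ is orthogonal. This proves \eqref{eq:minors}.

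On $\{|\mu|\le R\}$ we have $1\le|\Phi_k|\lesssim R^k$. So this ball is the union of $O((\log R)^{d_1})$ sets $E$ on which $2^{n_k}\le|\Phi_k|<2^{n_k+1}$ for all $k$. The polynomial map $\Phi=(2^{-n_k}\Phi_k)_k$ sends $E$ into a fixed ball. Let $\Phi'$ be its differential. By \eqref{eq:minors} and the Cauchy--Binet formula,
\[
|\cB_\mu|^{-1}\lesssim\det\big(\Phi'(\mu)^\intercal\Phi'(\mu)\big)^{1/2}\le\sum_\pi|\det(\pi\circ\Phi)'(\mu)|,\quad\mu\in E,
\]
where $\pi$ runs over the coordinate projections onto $\R^{d_2}$. By B\'ezout's theorem, every point has at most $d_1^{d_2}$ preimages under $\pi\circ\Phi$ at which the Jacobian is nonzero. The area formula now gives $\int_E|\cB_\mu|^{-1}\,d\mu\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:beta}
The number $\beta$ in \eqref{eq:beta} has the following properties.
\begin{enumerate}
\item[(i)] It does not depend on the choice of $L$, and $\beta_+(G'\times G'')\le\beta_+(G')+\beta_+(G'')$.
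\item[(ii)] We have $\beta\le d_2-1-\rho\le d_2-3$, where $\rho=\min_{\mu\ne0}\rank J_\mu$. On M\'etivier groups, $\beta=-d_1$.
\item[(iii)] If $d_2\ge4$, then $\beta\le d_2-4$, unless there is a unit vector $e\in\g_1$ such that
\begin{equation}\label{eq:exceptional}
J_\mu=v_\mu e^\intercal-e\,v_\mu^\intercal\quad\text{with }v_\mu\perp e,\quad\text{for all }\mu.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Up to bounded factors, $(\det M_\mu)^{-1}$ is the volume of the set where $|x|+|\omega_\mu(x,\cdot)|\le1$, and $\cC_\mu$ consists of the $\nu$ with $|\omega_\nu(x,\cdot)|\le1$ on this set. A change of inner product alters both by bounded factors. On a direct product with the product metric, the integrand in \eqref{eq:beta} is comparable to the product of the two integrands.

(ii) By \eqref{eq:cell}, $\cC_\mu$ contains the unit ball and $\pm\mu/\sqrt{d_1}$. Hence $|\cC_\mu|\gtrsim|\mu|$, and
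\begin{equation}\label{eq:V}
\cV(t)\lesssim t^{-1}\int_{t\le|\mu|\le2t}\frac{d\mu}{\det M_\mu}.
\end{equation}
By compactness of the sphere, the $\rho$ largest singular values of $J_\mu$ are comparable to $|\mu|$. Thus $\det M_\mu\gtrsim|\mu|^\rho$, and $\rho\ge2$ by skew-symmetry. On a M\'etivier group, $|\cC_\mu|\sim|\mu|^{d_2}$ and $\det M_\mu\sim|\mu|^{d_1}$ for $|\mu|\ge1$.

(iii) We have $\det M_\mu=\prod_j(1+b_j^2)\gtrsim|\mu|^2+|\omega_\mu\wedge\omega_\mu|^2$. Applying linear functionals to $\omega_\mu\wedge\omega_\mu$, we obtain a vector space of real quadratic forms in $\mu$. Suppose that it contains a form $\mathsf q$ of rank at least two. Then $\{|\mu|\le2:|\mathsf q(\mu)|\le\delta\}$ has measure $O(\delta\log(1/\delta))$ for small $\delta$, and \eqref{eq:V} yields
\[
\cV(t)\lesssim t^{d_2-3}\int_{|\mu|\le2}\frac{d\mu}{1+t^2\mathsf q(\mu)^2}\lesssim t^{d_2-4}\log t,\quad t\ge2.
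\]

Otherwise all these forms are multiples of a single square. Then
\[
\omega_\mu\wedge\omega_{\mu'}=y(\mu)y(\mu')\Xi
\]
for a linear form $y$ and a $4$-form $\Xi$. Assume that $\omega_{\mu_0}\wedge\omega_{\mu_0}\ne0$ for some $\mu_0$. If $0\ne\mu\in\ker y$, then $\omega_\mu=e_1\wedge e_2$ is decomposable and $\omega_{\mu_0}\wedge e_1\wedge e_2=0$. Hence $\omega_{\mu_0}=e_1\wedge e_3+e_2\wedge e_4$. The space $W$ spanned by $e_1,\dots,e_4$ is four-dimensional and is determined by $\omega_{\mu_0}$. So $\ker y$ is a subspace of $\Lambda^2W$ of dimension at least three on which the wedge product vanishes. The wedge product is nondegenerate on the six-dimensional space $\Lambda^2W$, so $\ker y$ equals its orthogonal complement. This complement contains $\mu_0$, a contradiction.

Therefore all $\omega_\mu$ are decomposable, and any two of the corresponding planes have a line in common. Such a family of planes either lies in a three-dimensional space, which gives $d_2\le3$, or has a common line, which gives \eqref{eq:exceptional}.
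\end{proof}

\section{A weighted Plancherel estimate on both layers}\label{sec:plancherel}

Let $\chi\in C_c^\infty(\g_2^*)$, and let $M$ be a matrix. We assume that
\begin{equation}\label{eq:admissible}
|x|\le|Mx|\lesssim|M_\mu x|\quad\text{for }x\in\g_1,\ \mu\in\supp\chi,\qquad|\partial^\alpha\chi|\le C_\alpha\quad\text{for all }\alpha.
\end{equation}
The estimates of this section depend on $\chi$ and $M$ only through the constants in \eqref{eq:admissible}. Let $\cK$ be the convolution kernel of
\[
T=(H\psi)(L)\,\chi(R\bU).
\]

\begin{proposition}\label{prop:plancherel}
For all $k\in\N$, we have $\|N_M^{2k}\,\cK\|_2\le C_kR^{2k+1/2}\|H\|_2$.
\end{proposition}

\begin{proof}
Put $g_\mu=\chi(R\mu)\cK_\psi^\mu\in\mathcal S(\g_1)$. Then
\[
\cK^\mu=\frac1{2\pi}\int_{-R}^R\hat H(-t)\,e^{-itL_\mu}g_\mu\,dt,\qquad\|\hat H\|_1\lesssim R^{1/2}\|H\|_2.
\]
The spectrum of $L_\mu$ lies above $c|\mu|$, so $g_\mu=0$ unless $|\mu|\lesssim1$. We only consider such $\mu$ with $R\mu\in\supp\chi$, and $|t|\le R$. By \eqref{eq:admissible},
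\begin{equation}\label{eq:S}
M=S(I+RJ_\mu)\quad\text{with }\|S\|\lesssim1.
\end{equation}

(1) \emph{The first layer.} We have $\|M\|\lesssim R$, and
\[
M\Gamma(t)=S\big(\Gamma(t)+\tfrac R2(e^{2tJ_\mu}-I)\big)=O(R).
\]
By \eqref{eq:egorov}, each component $(Mx(t))_i$ is a linear combination of the $x_l$ and $\partial_{x_l}$ with coefficients $O(R)$. Since the $g_\mu$ are bounded in $\mathcal S(\g_1)$,
\[
\|(Mx)_i^{2k}e^{-itL_\mu}g_\mu\|_2=\|(Mx(t))_i^{2k}g_\mu\|_2\lesssim R^{2k}.
\]
Plancherel's theorem in $u$ gives the desired bound for the weight $|Mx|^{2k}$.

(2) \emph{The second layer.} It remains to treat the weights $\nu_0(u)^k$, where $\nu_0\in\cB(M)$ is one of the principal semi-axes. Put $\nu=\nu_0/R$. By Plancherel's theorem it suffices to show that
\begin{equation}\label{eq:derivative}
\|\partial_\nu^k(e^{-itL_\mu}g_\mu)\|_{L^2(\g_1)}\lesssim R^k.
\end{equation}
The definition of $\cB(M)$ and \eqref{eq:S} give
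\begin{equation}\label{eq:tangent}
J_\nu=A_1J_\mu+J_\mu A_2+E,\qquad\|A_1\|,\|A_2\|\lesssim1,\quad\|E\|\lesssim R^{-1}.
\end{equation}
In particular $|\nu|\lesssim1$, so every Schwartz seminorm of $\partial_\nu^kg_\mu$ is $O(R^k)$.

Write $\langle V,W\rangle=\sum_lV_lW_l$ for vectors of operators. Since $J_\nu$ has trace zero, $\partial_\nu L_\mu=\langle J_\nu x,P\rangle$. Duhamel's formula and \eqref{eq:egorov} show that $\partial_\nu e^{-itL_\mu}=-ie^{-itL_\mu}\mathcal Q$, where
\[
\mathcal Q=\int_0^t\langle J_\nu x(s),P(s)\rangle\,ds=\langle J_\nu x,\Gamma(t)P\rangle+\langle\Lambda P,P\rangle
\]
and
\[
\Lambda=2\int_0^te^{-2sJ_\mu}J_\nu\Gamma(s)\,ds.
\]
We claim that
\begin{equation}\label{eq:coefficients}
\|\partial_\nu^k\Gamma(t)\|+\|\partial_\nu^k\Lambda\|\lesssim R^{k+1}\quad\text{for all }k\in\N.
\end{equation}
Replace $J_\mu$ in the definitions of $\Gamma$ and $\Lambda$ by $J=J_\mu+\zeta J_\nu$, where $\zeta\in\C$ and $|\zeta|\le1/R$. By Gronwall's inequality, $\|e^{2sJ}\|\lesssim1$ for $|s|\le R$, and so $\Gamma(s)=O(R)$. Moreover, \eqref{eq:tangent} remains true with $J$ in place of $J_\mu$, for a different $E=O(R^{-1})$. We insert it into $\Lambda$, use $2J\Gamma(s)=e^{2sJ}-I$ in the term with $A_1$, and integrate by parts in the term with $A_2$. This gives
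\begin{align*}
\Lambda={}&\int_0^te^{-2sJ}A_1(e^{2sJ}-I)\,ds-e^{-2tJ}A_2\Gamma(t)\\
&+\int_0^te^{-2sJ}A_2e^{2sJ}\,ds+2\int_0^te^{-2sJ}E\,\Gamma(s)\,ds=O(R).
\end{align*}
Cauchy's estimates in $\zeta$ yield \eqref{eq:coefficients}.

Thus $\mathcal Q$ is a polynomial of degree two in $x$ and $\nabla_x$, and the $k$-th derivatives of its coefficients along $\nu$ are $O(R^{k+1})$. Since
\[
\partial_\nu^k(e^{-itL_\mu}g_\mu)=e^{-itL_\mu}(\partial_\nu-i\mathcal Q)^kg_\mu,
\]
we obtain \eqref{eq:derivative}.
\end{proof}

\begin{corollary}\label{cor:local}
For $1\le p<2$ and all $\eps,n>0$,
\[
\|T\|_{p\to p}\lesssim\bigg(\frac{R^{Q(1+\eps)}}{|\det M|\,|\cB(M)|}\bigg)^{1/q}\|T\|_{p\to2}+C_nR^{-n}\|H\|_2.
\]
\end{corollary}

\begin{proof}
Let $\lambda=R^{1+\eps}$, and split $\cK=\cK'+\cK''$, where $\cK'$ is the restriction of $\cK$ to $\{N_M\le\lambda\}$. Note that $|\det M|\,|\cB(M)|\gtrsim1$. By \eqref{eq:gauge}, the Cauchy--Schwarz inequality and Proposition~\ref{prop:plancherel} with large $k$,
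\[
\|\cK''\|_1\lesssim\lambda^{Q/2-2k}R^{2k+1/2}\|H\|_2\lesssim R^{-n}\|H\|_2.
\]
Choose a maximal family of points $g_i$ with $N_M(g_i^{-1}g_{i'})>\lambda$ for $i\ne i'$. The sets $g_i\{N_M\le\lambda\}$ cover $G$. By \eqref{eq:gauge}, the sets $E_i=g_i\{N_M\le3\lambda\}$ have bounded overlap. Write $f=\sum_if_i$, where the $f_i$ have disjoint supports contained in $g_i\{N_M\le\lambda\}$. Then $f_i*\cK'$ is supported in $E_i$, and H\"older's inequality gives
\[
\|f_i*\cK'\|_p\le|E_i|^{1/q}\|Tf_i\|_2+\|\cK''\|_1\|f_i\|_p.
\]
It remains to sum the $p$-th powers.
\end{proof}

\section{A restriction type estimate}\label{sec:restriction}

Let $\chi\in C_c^\infty(\g_2^*)$ now satisfy
\begin{equation}\label{eq:radial}
0\le\chi\le1,\qquad|\partial_r^k\chi(r\mu)|\lesssim1\quad\text{for }k\le2,\ 1\le r\le2,\ \mu\in\g_2^*.
\end{equation}
For $1\le m\le d_1$, put
\[
\Omega(\chi)=\bigcup_{1\le r\le2}r^{-1}\supp\chi,\qquad w_m(\chi)=1+\sup_{\mu\in\supp\chi}\sigma_m(\mu).
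\]
The following is a localized variant of the truncated restriction type estimates of \cite{NiR,NiD}. We prove it by the method of Tomas \cite{To75}. No curvature in the variable $\mu$ is used.

\begin{proposition}\label{prop:restriction}
Let $m'=\max\{m,2\}$ and $2\le q\le m'+1$. Then, for every $\eps>0$,
\[
\|(H\psi)(L)\chi(R\bU)\|_{p\to2}\lesssim R^\eps\big(R^{-d_2}|\Omega(\chi)|\big)^{1/q}w_m(\chi)^{1/2}\|H\|_2.
\]
\end{proposition}

\begin{proof}
Put $a(\mu)=\chi(R\mu)$, $\Omega=R^{-1}\Omega(\chi)$ and $w=w_m(\chi)$. Let $c>0$ be a small and $T_1$ a large constant, and let $T_0=\max\{1,cR/w\}$. Choose $\theta\in C_c^\infty(-1,1)$ such that $\hat\theta\ge0$ on $\R$ and $\hat\theta\ge1$ on $[-1,1]$.

(1) \emph{Reduction to spectral windows.} For $\lambda\in\supp\psi$, let
\[
W_\lambda=T_0\,\hat\theta(T_0(L-\lambda))e^{-L}a(\bU)=\int\theta(t/T_0)e^{it\lambda}e^{-(1+it)L}a(\bU)\,dt.
\]
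We will show that
\begin{equation}\label{eq:window}
\|W_\lambda\|_{p\to p'}\lesssim R^\eps|\Omega|^{2/q}.
\end{equation}
To see that this suffices, let $F=H\psi$. Partition $\R$ into intervals $I_n$ of length $1/T_0$, and pick $\lambda_n\in I_n\cap\supp\psi$ whenever possible. Since $a^2\le a$, the spectral theorem gives
\[
\|F(L)a(\bU)f\|_2^2\lesssim T_0^{-1}\sum_n\sup_{I_n}|F|^2\,\langle W_{\lambda_n}f,f\rangle.
\]
The coefficient sum is the square of the Cowling--Sikora norm \cite{CoSi01}. Using $\sup_{I_n}|F|^2\le T_0\int_{I_n}|F|^2+2\int_{I_n}|FF'|$, we get
\[
T_0^{-1}\sum_n\sup_{I_n}|F|^2\lesssim(1+R/T_0)\|H\|_2^2\lesssim w\|H\|_2^2,
\]
and the proposition follows.

(2) \emph{Dyadic decomposition in time.} Split $\theta(t/T_0)$ smoothly into a piece supported where $|t|\le2T_1$ and pieces $\theta_T$ supported where $T\le|t|\le4T$, for dyadic $T_1\le T\le T_0$. The first piece satisfies \eqref{eq:window} by interpolation, because $|h_{1+it}^\mu|\lesssim1$. Let $W^T$ be the operator corresponding to $\theta_T$. Clearly $\|W^T\|_{2\to2}\lesssim T$. We claim that
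\begin{equation}\label{eq:decay}
\|W^T\|_{1\to\infty}\lesssim|\Omega|\,T^{-(m'-1)/2}(\log T)^{d_1}.
\end{equation}
Interpolation then gives $\|W^T\|_{p\to p'}\lesssim|\Omega|^{2/q}T^{1-(m'+1)/q}(\log T)^{d_1}$. The power of $T$ is nonpositive, so \eqref{eq:window} follows by summation.

Fix $\zeta\in C_c^\infty(1,2)$ with integral one, and put $a_\mu(r)=\zeta(r)r^{d_2}a(r\mu)$. Averaging over the substitutions $\mu\mapsto r\mu$, we write the kernel of $W^T$ at $(x,u)$ as $(2\pi)^{-d_2}\int_\Omega I(\mu)\,d\mu$, where
\[
I(\mu)=\iint a_\mu(r)\theta_T(t)e^{ir\mu(u)+it\lambda}h_z^{r\mu}(x)\,dt\,dr,\qquad z=1+it.
\]
Fix $\mu\in\Omega$. Call a singular value of $J_\mu$ \emph{slow} if it is at most $c/T$, and let $\kappa$ be the number of slow singular values. Since $\sigma_m(\mu)\le w/R\le c/T$, we have $\kappa\ge m$.

Let $b_1,\dots,b_n>c/T$ belong to the remaining planes. We expand their factors in \eqref{eq:mehler} by \eqref{eq:laguerre}, which gives
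\begin{equation}\label{eq:fast}
\sum_{\bk\in\N^n}e^{-zr\lambda_\bk}\prod_{j=1}^n\frac{rb_j}{2\pi}\ell_{k_j}(\tfrac12rb_j|x_j|^2),\qquad\lambda_\bk=\sum_j(2k_j+1)b_j.
\end{equation}
If $n=0$, this is read as a single term with $\lambda_\bk=0$.

(3) \emph{The case $\kappa\ge2$.} Let $s_1,\dots,s_\kappa\le2c/T$ be the slow singular values multiplied by $r$, and let $y\in\R^\kappa$ be the corresponding coordinates of $x$. The slow factor of $h_z^{r\mu}(x)$ has the form $A(t)e^{-\Phi(t)}$, where $|A|+T|A'|\lesssim T^{-\kappa/2}$ and
\[
\Phi(t)=\frac14\sum_{i=1}^\kappa s_i\coth(zs_i)\,y_i^2.
\]
For $s=0$, we read $s\coth(zs)$ as $1/z$. The function
\[
\re\big(s\coth(zs)\big)=\frac{s\sinh2s}{\cosh2s-\cos2ts}
\]
is positive and decreasing in $|t|$ on $\supp\theta_T$. So $\theta_TAe^{-\re\Phi}$ has supremum and total variation $O(T^{-\kappa/2})$.

Next, $s\coth(zs)=z^{-1}(1+O(|zs|^2))$, with the corresponding bounds for derivatives, and $z=it(1+O(1/T))$. For small $c$ and large $T_1$, it follows that
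\[
|\im\Phi'|\lesssim|y|^2T^{-2},\qquad|\im\Phi''|\sim|y|^2T^{-3}.
\]
Hence, for all $\tau\in\R\setminus\{0\}$,
\[
\Big|\int\theta_T(t)A(t)e^{it\tau-\Phi(t)}\,dt\Big|\lesssim T^{-\kappa/2}(T/|\tau|)^{1/2}.
\]
This is trivial if $T|\tau|\le1$. Otherwise we use van der Corput's lemma \cite[Chapter~VIII]{St93}, with the first derivative if $|y|^2T^{-2}$ is much smaller than $|\tau|$, and with the second derivative if it is not. Taking $\tau=\lambda-r\lambda_\bk$, we obtain
\[
|I(\mu)|\lesssim T^{-(\kappa-1)/2}\sum_\bk e^{-\lambda_\bk}\prod_jb_j\int_1^2\frac{dr}{|\lambda-r\lambda_\bk|^{1/2}}\lesssim T^{-(m'-1)/2}.
\]
Here the integral is bounded because $\lambda\sim1$, and $\sum_kb\,e^{-(2k+1)b}\le1/2$.

(4) \emph{The case $\kappa=1$.} Now $m'=2$ and $n\ge1$. The slow singular value is zero, since nonzero singular values have even multiplicity. The slow factor $(4\pi z)^{-1/2}e^{-|x_0|^2/(4z)}$ is $O(T^{-1/2})$ and does not depend on $r$.

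By Lemma~\ref{lem:laguerre}, the product of the Laguerre functions in \eqref{eq:fast} is a superposition of exponentials $e^{irv}$, $v\in\R$, of total mass $O(\prod_j\log(k_j+2))$. By \eqref{eq:radial} and two integrations by parts,
\[
\Big|\int a_\mu(r)r^ne^{-r\lambda_\bk}e^{ir(\mu(u)+v-t\lambda_\bk)}\,dr\Big|\lesssim\frac{e^{-\lambda_\bk/2}}{1+|\mu(u)+v-t\lambda_\bk|^2}.
\]
The integral of the right-hand side over $t\in\R$ is $O(e^{-\lambda_\bk/2}/\lambda_\bk)$. Since $\lambda_\bk\ge(2k_1+1)b_1$ and $b_j>c/T$,
\[
|I(\mu)|\lesssim T^{-1/2}\sum_\bk\frac{e^{-\lambda_\bk/2}}{(2k_1+1)b_1}\prod_{j=1}^nb_j\log(k_j+2)\lesssim T^{-1/2}(\log T)^{n+1}.
\]
This proves \eqref{eq:decay}.
\end{proof}

\section{Proof of the spectral multiplier estimates}\label{sec:proof}

By Proposition~\ref{prop:reduction}, we have to prove \eqref{eq:dyadic}. Its hypothesis $D/q_*\ge1/2$ holds since $q_*\le d_1+1\le d$. Normalize $\|H\|_2=1$. Suppose that $(\chi,M)$ satisfies \eqref{eq:admissible} and \eqref{eq:radial}, and that $2\le q\le\max\{m,2\}+1$. As $Q-d_2=d$, Corollary~\ref{cor:local} and Proposition~\ref{prop:restriction} give, for all $\eps,n>0$,
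\begin{equation}\label{eq:one-cell}
\|(H\psi)(L)\chi(R\bU)\|_{p\to p}\lesssim R^{d/q+\eps}\bigg(\frac{|\Omega(\chi)|\,w_m(\chi)^{q/2}}{|\cB(M)|\,|\det M|}\bigg)^{1/q}+R^{-n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Let $2\le q\le q_*$. Take $m=1$ if $q\le3$, and $m=d_1$ otherwise. Let $\chi_j$ be the partition of unity \eqref{eq:partition}, and put $T_j=(H\psi)(L)\chi_j(R\bU)$. Then $T_j=0$ unless $|\mu_j|\lesssim R$, which leaves $O(R^{d_2})$ indices.

By \eqref{eq:cell} and \eqref{eq:partition}, the pairs $(\chi_j,M_{\mu_j})$ satisfy \eqref{eq:admissible} uniformly. Every $\mu\in\Omega(\chi_j)$ satisfies $|\mu|_{\mu_j}\le\sqrt{d_1}+1$. This gives \eqref{eq:radial}, and also $|\Omega(\chi_j)|\lesssim|\cC_{\mu_j}|$.

(1) \emph{Summation over the cells.} Let $\tilde\chi_j$ be the affine image of a fixed bump function that equals $1$ on $\mu_j+\frac14\cC_{\mu_j}$ and is supported in $\mu_j+\frac12\cC_{\mu_j}$. The operators $S_j=\tilde\chi_j(R\bU)$ are uniformly bounded on $L^1$, and $T_j=S_jT_jS_j$. Lemma~\ref{lem:orth} and H\"older's inequality with $1/p=2/q+1/p'$ yield
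\[
\Big\|\sum_jT_j\Big\|_{p\to p}\lesssim\Big(\sum_j\|T_j\|_{p\to p}^{q/2}\Big)^{2/q}.
\]
We insert \eqref{eq:one-cell} with large $n$ and apply the Cauchy--Schwarz inequality. The result is
\[
\|(H\psi)(L)\|_{p\to p}\lesssim1+R^{d/q+\eps}\bigg(\sum_j\frac{|\cC_{\mu_j}|}{|\cB_{\mu_j}|}\bigg)^{1/q}\bigg(\sum_j\frac{w_m(\chi_j)^{q/2}}{\det M_{\mu_j}}\bigg)^{1/q}.
\]
The cells have bounded overlap, and all quantities are essentially constant on each cell. So the first sum is $O((\log R)^{d_1})$ by Proposition~\ref{prop:volume}, and the second is at most a constant times
\[
\Sigma=\int_{|\mu|\le CR}\frac{(1+\sigma_m(\mu))^{q/2}}{|\cC_\mu|\det M_\mu}\,d\mu.
\]
It remains to show that $\Sigma\lesssim R^{\beta_++\eps}$.

(2) \emph{The case $q>3$.} Here $q\le-2\beta$. Summing over dyadic $t$, we get
\[
\Sigma\lesssim1+\sum_{1\le t\le CR}t^{q/2}\cV(t)\lesssim R^\eps.
\]

(3) \emph{The case $q\le3$.} Without the numerator, the integral is $O(R^{\beta_++\eps})$ by the definition of $\beta$. This covers the region $\sigma_1\le1$. If $t\le\sigma_1(\mu)\le2t$ with $t\ge1$, then $|M_\mu x|\sim|J_\mu x|\sim t|M_{\mu/t}x|$ for all $x$. Hence
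\[
\det M_\mu\sim t^{d_1}\det M_{\mu/t},\qquad|\cC_\mu|\sim t^{d_2}|\cC_{\mu/t}|.
\]
After the substitution $\mu\mapsto t\mu$, this region contributes $O(t^{3/2-d_1}R^{\beta_++\eps})$. As $d_1\ge2$, the sum over dyadic $t$ converges.
\end{proof}

Corollary~\ref{cor:rank} follows from Theorem~\ref{thm:beta} and Proposition~\ref{prop:beta}\,(i), (ii).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The exponent $q=3$ corresponds to $p=6/5$, and $Q-4=d+d_2-4$. By Theorem~\ref{thm:beta} and Proposition~\ref{prop:beta}, only the case $d_2\ge4$ with \eqref{eq:exceptional} remains. We prove \eqref{eq:dyadic} with $D=d$ and $q\le3$ in this case.

Take a standard dyadic partition of unity on $\g_2^*$. Its members $\chi$ are supported where $1+|\mu|\sim t$, and only $O(\log R)$ values of $t\ge1$ contribute. Put $M=I+t\,ee^\intercal$. Since $|J_\mu x|\ge|v_\mu||\langle e,x\rangle|$ and $|v_\mu|\sim|\mu|$, condition \eqref{eq:admissible} holds. Condition \eqref{eq:radial} is clear. Moreover,
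\[
J_\nu=\frac{v_\nu e^\intercal}{1+t}M-M^\intercal\frac{e\,v_\nu^\intercal}{1+t},
\]
so $|\cB(M)|\gtrsim t^{d_2}\gtrsim|\Omega(\chi)|$. Finally $w_1(\chi)=1$, since $\rank J_\mu\le2<d_1$. By \eqref{eq:one-cell}, each piece has norm $O(R^{d/q+\eps})$.
\end{proof}

\begin{remark}\label{rem:constant}
If $J_\mu$ has the same rank for all $\mu\neq0$, then statement (1) holds with $D=d$, whatever the value of $\beta$. To see this, we may assume that $G$ is not a M\'etivier group, so that $w_1=1$. Use the dyadic partition from the last proof. The piece $t\sim1$ is covered by \eqref{eq:one-cell} with $M=I$.

For the other pieces, $|\mu|\sim t/R$. Constancy of the rank forces each $\omega_\nu$ to vanish on $\ker J_\mu\times\ker J_\mu$, and the nonzero singular values of $J_\mu$ are comparable to $|\mu|$. So \eqref{eq:tangent} holds with $E=0$ whenever $|\nu|\le t/R$. The proof of Proposition~\ref{prop:plancherel} then applies to the weight $|x|+|tu|^{1/2}$. Together with Proposition~\ref{prop:restriction} for $p=1$, it bounds the $L^1$-norm of the kernel by $R^\eps(R^Qt^{-d_2})^{1/2}(t/R)^{d_2/2}=R^{d/2+\eps}$.
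\end{remark}

\section{The case $(d_1,d_2)=(4,5)$}\label{sec:example}

We prove Theorem~\ref{thm:example} by applying stationary phase to Mehler's formula, as is done for the lower bound in \cite{MaMue16}. Here we work near the cone where the rank drops.

Let $\g_1=\mathbb H$ be the quaternions, and identify $\R^2$ with the span of the units $\mathbf i,\mathbf j$. Define $G$ and $L$ by
\[
\g_2^*=\im\mathbb H\times\R^2,\qquad J_{(\alpha,\gamma)}x=\alpha x-x\gamma.
\]
Statement (1) holds for $s>5$ by Theorem~\ref{thm:main}.

Suppose that $|\alpha|>|\gamma|>0$, and write $\hat\alpha=\alpha/|\alpha|$, $\hat\gamma=\gamma/|\gamma|$. The singular values of $J_{(\alpha,\gamma)}$ are $b_\pm=|\alpha|\pm|\gamma|$. The components of $x$ in the corresponding planes are $x_\pm=\frac12(x\pm\hat\alpha x\hat\gamma)$. For real $x$ we have $|x_+|=\frac12|x||\hat\alpha-\hat\gamma|$.

Fix $\theta\in C_c^\infty(1/2,2)$ and $\psi\in C_c^\infty(0,\infty)$, both equal to $1$ near $1$. For large $R$, let
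\[
F(\lambda)=\psi(\lambda)\int\theta(\tau)e^{-iR\tau(\lambda-1)}\,d\tau.
\]
Then $\|F\|_{L^2_s}+\|F\|_{L^2_{s,\sloc}}\lesssim R^{s-1/2}$ for $s\ge0$.

\begin{lemma}\label{lem:lower}
For large $R$, we have $\|\cK_F\|_1\gtrsim R^{9/2}$.
\end{lemma}

\begin{proof}
Left multiplication by a unit quaternion extends to an automorphism of $G$ that preserves $L$ and the measure on $\g_2$. So $\|\cK_F(x,\cdot)\|_{L^1(\g_2)}$ depends only on $|x|$. It therefore suffices to show that
\begin{equation}\label{eq:slice}
\|\cK_F(x,\cdot)\|_{L^1(\g_2)}\gtrsim R^{1/2}
\end{equation}
for real $x=Ry$, uniformly for $y$ in a small interval around $\sqrt2$.

We evaluate $\cK_F^\mu(x)$ at
\[
\mu=\mu(\xi,\gamma)=(\gamma+\xi/R,\gamma),\qquad\xi,\gamma\in\R^2,
\]
with $\gamma$ near $(1/4,0)$ and $\xi$ near $(b_0,0)$. The small number $b_0>0$ will be chosen below. Put $b=\langle\xi,\hat\gamma\rangle$. The quantities $b_+$, $Rb_-$ and $|x_+|^2$ are smooth functions of $(\xi,\gamma,y,1/R)$ up to $1/R=0$, and
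\[
b_+=2|\gamma|+O(R^{-1}),\qquad Rb_-=b+O(R^{-1}),\qquad|x_-|^2=R^2y^2-|x_+|^2.
\]

Since $b_+$ is close to $1/2$, all Laguerre terms with $k\ge1$ in the plane of $x_+$ together contribute $O(R^{-n})$ for every $n$. The cutoff $\psi$ may be removed from the term $k=0$ with the same error. In the plane of $x_-$ we use \eqref{eq:laguerre} at $z=iR\tau$. This is legitimate by a limiting argument, as $0<R\tau b_-<\pi$. Up to $O(R^{-n})$, we find that $\cK_F^\mu(x)$ equals
\[
\frac{b_+}{2\pi}e^{-b_+|x_+|^2/4}\int\frac{\theta(\tau)\,b_-}{4\pi i\sin(R\tau b_-)}\,e^{iR\tau(1-b_+)+\frac i4b_-\cot(R\tau b_-)|x_-|^2}\,d\tau.
\]
This has the form $R^{-1}\int e^{iR\varphi}A\,\theta\,d\tau$, where $A$ is a smooth nonvanishing function of $(\tau,\xi,\gamma,y,1/R)$, and
\[
\varphi=\tau(1-2r)+\tfrac14y^2\,b\cot(\tau b),\qquad r=|\gamma|.
\]
For $(r,b,y)$ near $(1/4,0,\sqrt2)$, the function $\varphi$ is strictly convex in $\tau$ and has a critical point near $\tau=1$. Let $\Psi(r,b)$ be the critical value, and put $\Phi(\xi,\gamma)=\Psi(|\gamma|,\langle\xi,\hat\gamma\rangle)$. Stationary phase gives
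\begin{equation}\label{eq:asymptotic}
\cK_F^{\mu(\xi,\gamma)}(x)=R^{-3/2}e^{iR\Phi(\xi,\gamma)}\big(A_0(\xi,\gamma,y)+O(R^{-1})\big),
\end{equation}
with $A_0$ smooth, nonvanishing and independent of $R$.

We check that $\Phi$ has a nondegenerate Hessian. The function $\Psi$ is even in $b$. From $b\cot(\tau b)=1/\tau-\tau b^2/3+O(b^4)$ we get
\[
\Psi(r,0)=y\sqrt{1-2r},\qquad\partial_b^2\Psi(r,0)=-y^2\tau/6\ne0,
\]
where $\tau$ is the critical point. Hence, for small $b_0>0$, the Hessian of $\Psi$ at $(1/4,b_0)$ is nondegenerate and $\partial_b\Psi(1/4,b_0)\ne0$.

The function $\Phi$ is invariant under $(\xi_2,\gamma_2)\mapsto(-\xi_2,-\gamma_2)$. So at $\xi=(b_0,0)$, $\gamma=(1/4,0)$ its Hessian splits into two blocks. The block in $(\gamma_1,\xi_1)$ is the Hessian of $\Psi$. In the other block, $\partial_{\xi_2}^2\Phi=0$ and $\partial_{\xi_2}\partial_{\gamma_2}\Phi=4\,\partial_b\Psi\ne0$. Both blocks are invertible.

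Let $\zeta\ge0$ be a nonzero bump function supported sufficiently close to this point. By \eqref{eq:asymptotic},
\[
R^{-3/2}\lesssim\bigg|\int_{\g_2}\cK_F(x,u)\bigg(\int_{\R^4}e^{-i\mu(\xi,\gamma)(u)-iR\Phi}\frac{\zeta}{A_0}\,d\xi\,d\gamma\bigg)du\bigg|.
\]
Since $\mu(\xi,\gamma)$ is linear in $(\xi,\gamma)$, the inner integral is $O(R^{-2})$, uniformly in $u$. This proves \eqref{eq:slice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Suppose that statement (1) holds for some $s\ge0$. Choose $\tilde\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\psi$. Then $\cK_F=F(L)\cK_{\tilde\psi}$, so $\|\cK_F\|_p\le C_pR^{s-1/2}$ for every $p>1$. By \eqref{eq:CMM} with large $a$, the integral of $|\cK_F|$ over $\{|g|\ge R^2\}$ is $O(1)$. Lemma~\ref{lem:lower} and H\"older's inequality give
\[
R^{9/2}\lesssim C_pR^{2Q/p'+s-1/2}+1.
\]
Letting $R\to\infty$ and then $p\to1$, we obtain $s\ge5$.
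\end{proof}

\end{document}
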